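\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\Br}{\operatorname{Br}}

\begin{document}

\title{Sharp bilinear weighted $L^2$ estimates in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\R^2$ be a one-dimensional Katz--Tao set. We prove that the bilinear extension operator of a curve with non-zero curvature maps $L^2$ to $L^2(X)$ with norm $O_\e(|X|^{1/5+\e})$. The exponent $1/5$ is optimal in this class of curves. For $n$ transverse arcs we obtain the exponent $n/(6n-2)$, which yields the optimal exponent $1/6$ for the broad operator.
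\end{abstract}

\maketitle

\section{Introduction}

This paper determines how much the planar bilinear restriction estimate improves on a one-dimensional fractal set, and shows that additional transverse directions improve it further.

\subsection{Overview}
Let $S\subset\R^2$ be a compact $C^2$ curve with non-zero curvature and arc length measure $\sigma_S$. Put
\[
E_Sf(p)=\int e^{ip\cdot\xi}f(\xi)\,d\sigma_S(\xi),\qquad p\in\R^2 .
\]
Two arcs of $S$ are \emph{$\nu$-transverse} if every normal line of one makes an angle at least $\nu$ with every normal line of the other. They are \emph{transverse} if this holds for some $\nu>0$.

\begin{definition}
A union of unit balls $X\subset\R^2$ is a {\bf Katz--Tao $1$-set} if $|X\cap B(p,r)|\le C_0r$ for all $p\in\R^2$ and $r\ge1$. For finite sets we use the same definition with cardinality in place of measure. The constant $C_0$ is regarded as fixed.
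\end{definition}

If $f_1,f_2$ are supported on transverse arcs, the bilinear $L^4$ estimate gives
\begin{equation}\label{question}
\big\||E_Sf_1\,E_Sf_2|^{1/2}\big\|_{L^2(X)}\lesssim |X|^{\alpha}\big(\|f_1\|_2\|f_2\|_2\big)^{1/2}
\end{equation}
with $\alpha=1/4$, for every set $X$. Wu \cite{Wu} lowered this exponent for Katz--Tao $1$-sets, at the price of replacing the bilinear operator by the smaller broad operator of Guth \cite{Guth}. Given a finitely overlapping cover $\Sigma$ of $S$ by $K^{-1}$-arcs, this operator is
\[
\Br_AE_Sf=\max_{\Sigma'\subset\Sigma,\ \#\Sigma'=A}\ \min_{\sigma\in\Sigma'}|E_S(f{\bf 1}_\sigma)| .
\]
Wu's theorem states that if $X\subset B_R$, $K\le R^{\e^4}$ and $A\ge R^{\e'}$, then
\begin{equation}\label{wu}
\|\Br_AE_Sf\|_{L^2(X)}\le C_{\e,\e'}R^\e|X|^{\alpha}\|f\|_2
\end{equation}
with $\alpha=2/9$. He also showed that $\alpha\ge1/6$ is necessary for the parabola. Cao, Guo, Li and Wang \cite{CGLW} extended the theorem to weights of other dimensions. Zhao and Zhao \cite{ZZ} proved \eqref{wu} with $\alpha=13/62$ and conjectured it with $\alpha=1/6$ for the parabola. The proofs in \cite{Wu,ZZ} rest on the two-ends Furstenberg estimate of Wang and Wu \cite{WW}, and for this reason they ask for a power of $R$ many directions at each point.

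Our main theorem needs only two directions, and it is sharp.

\begin{theorem}\label{bilinear}
Let $S_1,S_2\subset S$ be transverse arcs, let $f_i\in L^2(S_i)$, and let $X\subset\R^2$ be a Katz--Tao $1$-set. Then for every $\e>0$,
\begin{equation}\label{main}
\big\||E_Sf_1\,E_Sf_2|^{1/2}\big\|_{L^2(X)}\le C_\e|X|^{1/5+\e}\big(\|f_1\|_2\|f_2\|_2\big)^{1/2}.
\end{equation}
More generally,
\begin{equation}\label{mixed}
\int_X|E_Sf_1|^{q_1}|E_Sf_2|^{q_2}\le C_{q_1,q_2}\|f_1\|_2^{q_1}\|f_2\|_2^{q_2}
\end{equation}
whenever $q_1,q_2>0$ satisfy
\begin{equation}\label{range}
q_1+q_2>\tfrac{10}3,\qquad 3q_1+2q_2>8,\qquad 2q_1+3q_2>8 .
\end{equation}
There are two transverse arcs on a real analytic oval for which $1/5$ cannot be lowered, and for which \eqref{mixed} fails if any inequality in \eqref{range} is strictly reversed.
\end{theorem}

With more arcs the exponent decreases. Put
\[
\alpha_n=\frac n{6n-2},\qquad q(n)=\frac{6n-2}{2n-1},\qquad\text{so that}\qquad \alpha_n=\frac12-\frac1{q(n)}.
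\]
The first few values are $\alpha_2=1/5$, $\alpha_3=3/16$ and $\alpha_4=2/11$.

\begin{theorem}\label{multi}
There is an absolute constant $C$ with the following property. Let $n\ge2$ and $K\ge1$, and let $f_1,\dots,f_n$ be supported on pairwise $K^{-1}$-transverse arcs of $S$. Then for every Katz--Tao $1$-set $X$ and every $\e>0$,
\[
\big\|\min_i|E_Sf_i|\big\|_{L^2(X)}\le C_{n,\e}K^{Cn}|X|^{\alpha_n+\e}\max_i\|f_i\|_2 .
\]
\end{theorem}

The following two examples prove the sharpness assertions in Theorem \ref{bilinear}. In both, $L$ is a large integer and $\e_0$ is a small constant.

\smallskip
\noindent{\bf First example.} Let $S$ be the oval $\xi_1^2=\xi_2-\xi_2^3$, $0\le\xi_2\le1$, which has non-zero curvature. Near the origin it is given by $\xi_2=\xi_1^2+O(\xi_1^6)$. Near a point $\zeta\in S$ with $\zeta_2=3^{-1/2}$ it is given by $\xi-\zeta=(O(s^2),s)$. Let $f_1$ and $f_2$ be the indicator functions of the parts of these two arcs on which, respectively,
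\[
\xi_1\in\bigcup_{|k|\le L}\big(kL^{-2}+[0,L^{-4}]\big),\qquad
s\in\bigcup_{|k|\le L^2}\big(kL^{-4}+[0,L^{-5}]\big).
\]
Both parts have length $\sim L^{-3}$. Let $X$ be the union of the unit balls centered at
\[
(2\pi L^2j,\ 2\pi L^4l+v),\qquad j,l,v\in\Z,\quad |j|,|v|\le\e_0L^2,\quad |l|\le\e_0L .
\]
Then $|X|\sim L^5$. By considering separately $r\le L^2$, $L^2\le r\le L^4$ and $r\ge L^4$, we see that $X$ is a Katz--Tao $1$-set. For $p\in X$, the phase $p\cdot\xi$ lies in $2\pi\Z+O(\e_0)$ on the support of $f_1$, and so does $p\cdot(\xi-\zeta)$ on the support of $f_2$. Hence $|E_Sf_i|\gtrsim L^{-3/2}\|f_i\|_2$ on $X$. This forces $\alpha\ge1/5$ in \eqref{question} and $q_1+q_2\ge10/3$ in \eqref{mixed}. It also shows that $\alpha_2$ is optimal in Theorem \ref{multi}.

The example interlaces two lattice constructions of the kind introduced in \cite{BBCRV}. Between the scales $L^k$ and $L^{k+1}$, the set $X$ follows the first wave when $k\in\{1,4\}$ and the second when $k\in\{2,3\}$. This is Schur's partition of $\{1,2,3,4\}$ into two sum-free sets.

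\smallskip
\noindent{\bf Second example.} Take any two transverse arcs on any $S$. After an affine change of variables, they contain pieces of the form $\xi_2=O(\xi_1^2)$ and $\xi-\zeta=(O(s^2),s)$. Keep $f_1$, let $f_2$ be the indicator function of $|s|\le L^{-2}$, and keep only the balls with $l=0$. Now $|X|\sim L^4$, and on $X$ we have $|E_Sf_1|\gtrsim L^{-3/2}\|f_1\|_2$ and $|E_Sf_2|\gtrsim L^{-1}\|f_2\|_2$. Thus \eqref{mixed} requires $3q_1+2q_2\ge8$, and by symmetry $2q_1+3q_2\ge8$. Also \eqref{question} requires $\alpha\ge3/16$, so the exponent $1/6$ fails for the bilinear operator on every curve.

\smallskip
We do not settle the boundary of \eqref{range}. For the circle and the parabola themselves, we only locate the optimal exponent in \eqref{question} within $[3/16,1/5]$. We also do not know whether Theorem \ref{multi} holds with $1/6$ in place of $\alpha_n$ for some fixed $n\ge3$.

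\smallskip
The proof attaches to each point of a level set a tree of frequencies that accounts for the size of $E_Sf_i$ at that point. We record the entropies of the resulting point-direction pairs in rectangles of all shapes, and pass to a limit. The Furstenberg set theorem of Ren and Wang \cite{RW} then becomes a pointwise constraint on the derivatives of the limit. We integrate this constraint in two ways, by a maximum principle and by Mann's theorem on sumsets \cite{Mann}.

Several ideas come from earlier work. Multi-parameter branching functions of point-line pairs are due to Cohen, Pohoata and Zakharov \cite{CPZ}. The use of \cite{RW} on ranges of scales where a branching function is almost linear follows \cite{DW,WW}. Lemma \ref{maxprinciple} below is a counterpart of the dual two-ends inequality used in \cite{Wu}. Sorting wave packets by amplitude along a long sequence of scales is familiar from \cite{GMW}. Entropies of lines at several scales are also used, for a different Fourier problem, in \cite{L6}.

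\subsection{Applications}
Letting $n$ grow gives the optimal exponent for the broad operator, with a number of arcs that does not depend on the size of $X$.

\begin{corollary}\label{broad}
There is a constant $C$, depending only on $S$ and on the overlap of $\Sigma$, such that for $0<\e<1$, $A\ge C/\e$ and every Katz--Tao $1$-set $X$,
\[
\|\Br_AE_Sf\|_{L^2(X)}\le C_\e K^{C/\e}|X|^{1/6+\e}\|f\|_2 .
\]
In particular, \eqref{wu} holds with $\alpha=1/6$ for all small $\e$, which proves \cite[Conjecture 1.5]{ZZ}.
\end{corollary}

Theorem \ref{bilinear} places no restriction on the diameter of $X$. It therefore leads to a bilinear maximal estimate that is global in space and time.

\begin{corollary}\label{schrodinger}
Let $I_1,I_2\subset\R$ be disjoint compact intervals and let $r>5/3$. If $\widehat{u_i}$ is supported in $I_i$, then
\[
\Big\|\sup_{t\in\R}\big|e^{it\partial_x^2}u_1\cdot e^{it\partial_x^2}u_2\big|\Big\|_{L^r(\R)}\le C_{r,I_1,I_2}\|u_1\|_2\|u_2\|_2 .
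\]
\end{corollary}

\medskip
\noindent{\bf Notation:} Constants in $\lesssim$ and $\sim$ may depend on $S$, $C_0$ and fixed parameters such as $n$ and $\e$. We write $\#P$ for cardinality and $r_+=\max\{r,0\}$. The Shannon entropy $H$ is always taken to base $R$.

\section{Proof of Theorems \ref{bilinear} and \ref{multi}}

\subsection{Preliminary reductions}
Both theorems follow from a local estimate for level sets.

\begin{proposition}\label{local}
There is an absolute constant $C_1$ with the following property. Let $n\ge2$, $0<\kappa<1/100$ and $R\ge R_0(n,\kappa,S,C_0)$. Let $P$ be a finite Katz--Tao $1$-set contained in a ball of radius $R$. Suppose that $f_1,\dots,f_n$ are supported on pairwise $R^{-\kappa}$-transverse arcs, and that $|E_Sf_i|\ge1$ on $P$ for every $i$. Then
\begin{align}
\#P&\le R^{C_1n\kappa}\|f_1\|_2^{4/3}\|f_2\|_2^2,\label{local1}\\
\#P&\le R^{C_1n\kappa}\sum_i\|f_i\|_2^{q(n)}.\label{local2}
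\end{align}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{bilinear} and \ref{multi}, assuming Proposition \ref{local}]
\

{\bf Step 1: Removing the radius.} Let $P$ be any finite Katz--Tao $1$-set. Suppose that the arcs $S_i$ supporting the $f_i$ are pairwise $K^{-1}$-transverse, and that $|E_Sf_i|\ge1$ on $P$. We claim that \eqref{local1} and \eqref{local2} hold with $R^{C_1n\kappa}$ replaced by $C_{n,\e}K^{C_1n}(\#P)^\e$.

Put $L=\#P$. For \eqref{local1} it is enough to take $n=2$. Since $\|f_i\|_2\gtrsim1$, we may assume that $L\ge2$ and that $\|f_i\|_2\le L$ for all $i$. Join two points of $P$ if their distance is at most $L^{12}$, and let $Y$ range over the connected components of this graph. Each $Y$ has diameter at most $L^{13}$.

Fix $i$. Let $E_Y:L^2(S_i)\to\ell^2(Y)$ be the restriction of $E_S$, and let $\Pi_Y$ be the spectral projection of $E_Y^*E_Y$ for $[L^{-4},\infty)$. Then $\|E_Y(f_i-\Pi_Yf_i)\|\le L^{-1}$, so $|E_S\Pi_Yf_i|\ge1/2$ on $Y$. Van der Corput's lemma gives
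\begin{equation}\label{decay}
|E_S{\bf 1}_{S_i}(p)|\lesssim(1+|p|)^{-1/2},
\end{equation}
and hence $\|E_YE_{Y'}^*\|\lesssim L^{-5}$ for $Y\ne Y'$. Since $\Pi_Y=U_YE_Y$ for an operator $U_Y$ of norm at most $L^2$, we get $\|\Pi_Y\Pi_{Y'}\|\lesssim L^{-1}$. By Schur's test, $\sum_Y\|\Pi_Yf_i\|_2^2\lesssim\|f_i\|_2^2$.

Choose $\kappa$ with $13C_1n\kappa\le\e$, and let $R=\max\{L^{13},K^{1/\kappa},R_0\}$. Apply Proposition \ref{local} to each $Y$ and the functions $2\Pi_Yf_i$. Summing over $Y$ proves the claim.

\smallskip
{\bf Step 2: Summing over level sets.} Let $\|f_1\|_2=\|f_2\|_2=1$. For dyadic $\lambda_1,\lambda_2\lesssim1$, let $P_\lambda$ be the subset of $P$ on which $|E_Sf_i|\sim\lambda_i$ for $i=1,2$. The usual $TT^*$ argument with \eqref{decay} gives
\[
\lambda_i^2\,\#P_\lambda\lesssim\sup_p\sum_{p'\in P_\lambda}(1+|p-p'|)^{-1/2}\lesssim(\#P_\lambda)^{1/2}.
\]
Together with Step 1, this shows that $\#P_\lambda\lesssim_\e(\lambda_1^{-r_1}\lambda_2^{-r_2})^{1+\e}$ when $(r_1,r_2)$ is one of
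\[
(4,0),\quad(2,\tfrac43),\quad(\tfrac43,2),\quad(0,4).
\]
The same bound then holds on the convex hull of these points. Under \eqref{range}, the hull contains a point with $r_1<q_1$ and $r_2<q_2$. Summing over $\lambda_1,\lambda_2$, we obtain
\begin{equation}\label{discrete}
\sum_{p\in P}|E_Sf_1(p)|^{q_1}|E_Sf_2(p)|^{q_2}\lesssim\|f_1\|_2^{q_1}\|f_2\|_2^{q_2}.
\end{equation}
In the same way, $\sum_{p\in P}\min_i|E_Sf_i(p)|^q\lesssim K^{2C_1n}\max_i\|f_i\|_2^q$ for $q>q(n)$.

In each closed unit lattice square that meets $X$, choose a point where the relevant integrand is largest. These points satisfy the Katz--Tao condition with a constant $O(C_0)$. So both estimates hold with $\int_X$ in place of $\sum_P$. This proves \eqref{mixed}. H\"older's inequality, with $q_1=q_2$ close to $5/3$ and $q$ close to $q(n)$, gives \eqref{main} and Theorem \ref{multi}.
\end{proof}

We prove Proposition \ref{local} by contradiction. Fix $n$ and $\kappa$, and suppose that along a sequence $R\to\infty$ either \eqref{local2} fails, or $n=2$ and \eqref{local1} fails. Since $\#P\lesssim R$, we have $1\lesssim\|f_i\|_2\le R$. We pass to subsequences freely.

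Let $N=N(R)$ be an integer that tends to infinity slowly, and put $\eta=1/N$. Replacing $R$ by a larger number of size $R^{1+o(1)}$, we may assume that $\Delta=R^\eta$ is a power of $2$. From now on, $\lessapprox$ hides a factor $(\log R)^{C(n,N)}$. We let $N$ grow so slowly that all such factors below are $R^{o(\eta^3)}$.

Cut $S$ into $O(R^{2\kappa})$ arcs of length less than $R^{-2\kappa}$. By pigeonholing, we may assume that each $f_i$ is supported on one of them. This costs a factor $O(R^{2n\kappa})$ in $\#P$ and a factor $O(R^{2\kappa})$ in $\|f_i\|_2$. For each $i$, we rotate the coordinates and absorb the arc length density into $f_i$. Then $|E_Sf_i|=|Ef_i|$, where
\[
Ef(p)=\int e^{i(p_1\xi+p_2\Phi(\xi))}f(\xi)\,d\xi
\]
and $f_i$ is supported in $[0,R^{-2\kappa})$. The coordinates and the function $\Phi$ depend on $i$. We extend $\Phi$ to a $C^2$ function on $[-1,2]$ with $|\Phi'|\lesssim1$ and $|\Phi''|\sim1$.

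Let $\beta=\lim\log_R\#P$ and $\beta_i=\lim\log_R\|f_i\|_2^2$. If $C_1$ is large enough, we reach a contradiction by proving
\begin{align}
3\beta&\le2\beta_1+3\beta_2+12\kappa,\label{goal1}\\
(2n-1)\beta&\le(3n-1)\max_i\beta_i+O(n^2\kappa),\label{goal2}
\end{align}
where the implied constant is absolute.

\subsection{Wave packets and lemmas}
For $\rho\ge1$, put $W_\rho(v)=(1+v^2/\rho^2)^{-1}$ and
\[
\cE_\rho f(p)=\int_\R|Ef(v,p_2)|^2\,W_\rho(v-p_1)\,dv .
\]
The square root of $\cE_\rho f(p)$ is a seminorm in $f$, and $\cE_\rho f\lesssim\|f\|_2^2$. We write $f_\theta=f{\bf 1}_\theta$. For a family $G$ of disjoint intervals we write $f_G=\sum_{\theta\in G}f_\theta$.

\begin{lemma}\label{energy}
Let $\theta\subset[0,1)$ be an interval of length $1/\rho$, and let $\xi\in\theta$.
\begin{enumerate}
\item $|Ef_\theta(p)|^2\lesssim\rho^{-1}\cE_\rho f_\theta(p)$.
\item If $\rho'\le\rho$, $|p_2'-p_2|\lesssim\rho^2$ and $|p_1'-p_1+(p_2'-p_2)\Phi'(\xi)|\lesssim\rho$, then
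\[
\cE_{\rho'}f_\theta(p')\lesssim(\rho'/\rho)\,\cE_\rho f_\theta(p).
\]
\item If $G$ consists of disjoint intervals of length $1/\rho$, then $\cE_\rho f_G\lesssim\sum_{\theta\in G}\cE_\rho f_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a bump function adapted to $2\theta$ that equals $1$ on $\theta$. Then $Ef_\theta(\cdot,p_2+t)=(2\pi)^{-1}Ef_\theta(\cdot,p_2)*E\chi(\cdot,t)$. For $|t|\lesssim\rho^2$, two integrations by parts give $|E\chi(v,t)|\lesssim\rho^{-1}W_\rho(v+t\Phi'(\xi))$. By the Cauchy--Schwarz inequality,
\[
|Ef_\theta(v,p_2+t)|^2\lesssim\rho^{-1}\cE_\rho f_\theta(v+t\Phi'(\xi),p_2).
\]
This contains (1). It also gives (2), since $W_\rho*W_{\rho'}\lesssim\rho'W_\rho$.

For (3), note that $W_1(v)\sim(\frac{\sin v}v)^2+(\frac{\sin(v-1)}{v-1})^2$. So $W_\rho$ is comparable to a function with Fourier support in $[-2/\rho,2/\rho]$. With respect to that weight, each $Ef_\theta(\cdot,p_2)$ is orthogonal to all but $O(1)$ of the others.
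\end{proof}

Let $x,y,z\ge0$ be multiples of $\eta$ with $x,y\le1$ and $z\le x+y$. For a pair $(p,\xi)\in\R^2\times[0,1)$, define
\[
\xi_y=R^{-y}\lfloor R^y\xi\rfloor,\qquad t_z=\lfloor p_2/R^z\rfloor,\qquad
\cC(x,y,z)=\Big(\xi_y,\ t_z,\ \Big\lfloor\frac{p_1+p_2\Phi'(\xi_y)}{R^x}\Big\rfloor\Big).
\]
A value of $\cC(x,y,z)$ specifies a frequency interval of length $R^{-y}$, together with a parallelogram of width $R^x$ and height $R^z$ that points in the corresponding normal direction. We abbreviate
\[
T(x,z)=\cC(x,z-x,z),\qquad Q(x)=\cC(x+\eta,x,2x).
\]
Thus $T(x,2x)$ has the shape of a wave packet, and $Q(x)$ consists of $\Delta$ such packets side by side.

\begin{lemma}\label{selection}
There are a finite set $\Omega\subset P\times[0,1)^n$ and, for each $i$, positive numbers $\mu_x$ and $\nu_x$ indexed by multiples of $\eta$, with $\mu_0=1$, such that the following holds. Choose $(p,\xi^1,\dots,\xi^n)$ uniformly from $\Omega$, fix $i$, and write $\xi=\xi^i$. Then, up to errors $o(\eta^3)$,
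\begin{gather}
H(p)=\log_R\#P,\qquad H(\xi_{x+\eta}\mid\xi_x,p)=\log_R\nu_x,\label{sel1}\\
\log_R\frac{\nu_x\mu_{x+\eta}}{\mu_x}\ge\max\big\{\eta-\log_R\nu_x,\ H(T(x,2x)\mid Q(x))\big\},\label{sel2}\\
\log_R\mu_1+H(\xi_1)\le\log_R\|f_i\|_2^2.\label{sel3}
\end{gather}
Moreover, $\Omega$ is uniform: each variable $\cC(x,y,z)$, and each pair $(\cC(x,y,z),\xi_{y'})$, takes all of its values with the same probability up to a factor $\lessapprox1$.
\end{lemma}

\begin{proof}
Fix $f=f_i$ and $p\in P$. We construct a random decreasing sequence of dyadic intervals, starting from $[0,1)$. At the stage $x=k\eta$ we have an interval $\tau$ of length $1/\rho$, where $\rho=R^x$, and a number $\mu_x\ge R^{-2k}$ such that
\[
\cE_\rho f_\tau(p)\gtrsim\mu_x .
\]
For $x=0$ this holds with $\mu_0=1$ by Lemma \ref{energy}(1).

The pair $(p,\tau)$ determines a value $Q$ of $Q(x)$. Let $p_Q$ be the center of its parallelogram. Divide $\tau$ into $\Delta$ equal intervals $\theta$. By Lemma \ref{energy}(2), each $\cE_{\Delta\rho}f_\theta$ is comparable on $Q$ to its value at $p_Q$. By the same estimate, every family $G$ of these intervals satisfies
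\begin{equation}\label{triangle}
\cE_\rho f_G(p)\lesssim(\#G)^2\Delta^{-1}\max_{\theta\in G}\cE_{\Delta\rho}f_\theta(p_Q).
\end{equation}
In particular, the intervals with $\cE_{\Delta\rho}f_\theta(p_Q)<R^{-2(k+1)}$ make a negligible contribution to $\cE_\rho f_\tau(p)$. Sort the others into the families
\[
G(Q,\mu)=\{\theta:\mu\le\cE_{\Delta\rho}f_\theta(p_Q)<2\mu\},\qquad\mu\text{ dyadic}.
\]
There are $\lessapprox1$ such families, so we can fix one of them, $G=G(Q,\mu_{x+\eta})$, with
\begin{equation}\label{significant}
\cE_\rho f_G(p)\gtrapprox\mu_x .
\end{equation}
Let $\nu_x$ be the dyadic number with $\nu_x\le\#G<2\nu_x$. Choose the next interval uniformly from $G$. After $N$ steps, let $\xi^i$ be the left endpoint of the last interval.

Now choose $p$ uniformly from $P$, and run this process independently for each $i$. The full list of the numbers $\mu_x,\nu_x$ has $\lessapprox1$ possible values, so one value has probability $\gtrapprox1$. Let $\Omega$ be the set of outcomes with this list. Then
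\begin{equation}\label{omega}
\#\Omega\gtrapprox\#P\prod_i\prod_x\nu_x .
\end{equation}

Next we make $\Omega$ uniform. Let $\mathcal P_1,\dots,\mathcal P_J$ be the partitions of $\Omega$ defined by the variables in the statement, so that $J=O_{n,N}(1)$. On a subset of density $\gamma\gtrapprox1$, the atom of $\mathcal P_j$ through each point has size in a fixed range $[k_j,2k_j)$, for every $j$. At most $\#\Omega/k_j$ atoms of $\mathcal P_j$ meet this subset. Repeatedly delete any atom that retains fewer than $\gamma k_j/(2J)$ of its points. At most half of the subset is deleted, and we rename the rest $\Omega$. It is uniform and still satisfies \eqref{omega}.

By the chain rule, $\log_R\#\Omega\le H(p)+\sum_i\sum_xH(\xi^i_{x+\eta}\mid\xi^i_x,p)$. The terms on the right are at most $\log_R\#P$ and $\log_R(2\nu_x)$ respectively. So \eqref{omega} gives \eqref{sel1}.

From \eqref{triangle} and \eqref{significant} we get $\mu_x\lessapprox\nu_x^2\Delta^{-1}\mu_{x+\eta}$. This is the first bound in \eqref{sel2}. For the second, fix a value $Q$ of $Q(x)$. All outcomes in $\Omega$ with this value use the same family $G=G(Q,\mu_{x+\eta})$. Let $T$ range over the values of $T(x,2x)$ on these outcomes, and let $p_T$ be their centers. Apply Lemma \ref{energy}(2) to $f_G$, which is supported in $\tau$. By \eqref{significant}, we find that $\cE_\rho f_G(p_T)\gtrapprox\mu_x$. The points $p_T$ are $\rho$-separated, and they lie on the horizontal line through $p_Q$ within distance $\Delta\rho$ of $p_Q$. So the sum of their weights $W_\rho$ is at most a constant times the weight $W_{\Delta\rho}$ centered at $p_Q$. By Lemma \ref{energy}(3),
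\[
\#\{T\}\,\mu_x\lessapprox\cE_{\Delta\rho}f_G(p_Q)\lesssim\nu_x\mu_{x+\eta}.
\]
This completes the proof of \eqref{sel2}.

Finally, each interval $\theta$ reached at the last stage has $\|f_\theta\|_2^2\gtrsim\mu_1$. There are $O(\|f\|_2^2/\mu_1)$ such intervals, which gives \eqref{sel3}.
\end{proof}

We will use two known theorems. Write $|Z|_\delta$ for the $\delta$-covering number. A non-empty bounded set $Z\subset\R^2$ is a \emph{$(\delta,s,C)$-set} if $|Z\cap B|_\delta\le Cr^s|Z|_\delta$ for every ball $B$ of radius $r\ge\delta$. We identify the line $p_1=\lambda p_2+\lambda'$, where $|\lambda|\lesssim1$, with the point $(\lambda,\lambda')$.

\begin{theorem}[Ren--Wang {\cite[Theorem 4.1]{RW}}]\label{RW}
Let $s\in(0,1]$, $t\in(0,2]$ and $\e>0$. There is $\e'>0$ such that the following holds for small $\delta$. Let $Z\subset[0,1]^2$ be a $(\delta,t,\delta^{-\e'})$-set. For each $p\in Z$, let $\mathcal L(p)$ be a $(\delta,s,\delta^{-\e'})$-set of lines through $p$. Then
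\[
\Big|\bigcup_{p\in Z}\mathcal L(p)\Big|_\delta\ge\delta^{\,\e-s-\min\{t,\,(s+t)/2,\,1\}}.
\]
\end{theorem}

\begin{theorem}[Mann \cite{Mann}]\label{Mann}
Let $U_1,U_2$ be sets of non-negative integers that contain $0$. Suppose that $\#(U_l\cap[1,k])\ge\sigma_lk$ for $l=1,2$ and all $1\le k\le k_0$. Then
\[
\#\big((U_1+U_2)\cap[1,k_0]\big)\ge\min\{1,\sigma_1+\sigma_2\}\,k_0 .
\]
\end{theorem}

We need a version of Mann's theorem for measurable functions.

\begin{definition}
A triple $(r_1,r_2,r_3)$ of real numbers is {\bf admissible} if $\min_lr_l\le0$ or $r_1+r_2+r_3\le1$.
\end{definition}

Admissibility is preserved when the entries are permuted, decreased, or replaced by their positive parts.

\begin{lemma}\label{mannlemma}
Let $F_1,F_2,F_3:[0,\ell]\to[0,1]$ be measurable. Suppose that the triple $(F_1(x),F_2(y),F_3(x+y))$ is admissible for almost all $x,y\ge0$ with $x+y\le\ell$. Suppose also that $\int_0^wF_l\ge\sigma_lw$ for $l=1,2$ and all $w\le\ell$, where $\sigma_1,\sigma_2>0$. Then
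\[
\int_0^\ell F_3\le(1-\sigma_1-\sigma_2)_+\,\ell .
\]
\end{lemma}

\begin{proof}
Rescale so that $\ell=1$, and extend the functions by zero. Take $\zeta_1,\zeta_2$ independent and uniform in $[0,1]$, and put $\zeta_3=\zeta_1+\zeta_2$. For a large integer $J$, let $F_{l,j}=F_l((j+\zeta_l)/J)$. Almost surely, all triples $(F_{1,j},F_{2,j'},F_{3,j+j'})$ with $j,j'\ge0$ are admissible. For $F\in L^1$, the expectation of $J^{-1}\sum_j|F((j+\zeta_l)/J)|$ is $\|F\|_1$. Approximating each $F_l$ in $L^1$ by continuous functions, we can therefore choose the shifts so that, as $J\to\infty$,
\[
\max_{0\le k\le J}\Big|\sum_{0\le j<k}F_{l,j}-J\int_0^{k/J}F_l\Big|=o(J),\qquad\sum_k|F_{3,k}-F_{3,k-1}|=o(J).
\]

Fix $0<\sigma_l'<\sigma_l$. For $l=1,2$, let $k_l\in[0,J]$ minimize $\sum_{0\le j<k}(F_{l,j}-\sigma_l')$. Then $k_l=o(J)$. Shift the indices of the three sequences by $k_1$, $k_2$ and $k_1+k_2$, and put $J'=J-k_1-k_2$. We now have $\sum_{0\le j<k}F_{l,j}\ge\sigma_l'k$ for $k\le J'$ and $l=1,2$. For a large integer $L$, the sets
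\[
U_l=\bigcup_{j\ge0:\ F_{l,j}>0}\big\{jL,\ jL+1,\ \dots,\ jL+\lceil LF_{l,j}\rceil\big\}
\]
therefore satisfy the hypotheses of Theorem \ref{Mann}, with densities $\sigma_l'$ and $k_0=J'L$.

If $F_{3,k}$ and $F_{3,k-1}$ are both positive, admissibility shows that $U_1+U_2$ has at most $L(1-F_{3,k})+3$ elements in $(kL,(k+1)L]$. So in all cases it has at most $L(1-F_{3,k}+|F_{3,k}-F_{3,k-1}|)+3$ elements there. Sum over $0\le k<J'$, apply Theorem \ref{Mann}, and let $L$ and then $J$ tend to infinity. We get $\min\{1,\sigma_1'+\sigma_2'\}\le1-\int F_3$. Now let $\sigma_l'\to\sigma_l$.
\end{proof}

\subsection{The limiting profiles}
The next proposition contains everything that we will use about $P$ and the functions $f_i$. Informally, $R^{b(x)}$ is the number of points of $P$ in an $R^x$-ball, and $R^{a_i(x)}$ is the relevant $L^2$ mass of $Ef_i$ that passes through this ball. Likewise, $R^{c_i(x,z)}$ counts the points in an $R^x\times R^z$ rectangle directed along the $i$-th wave.

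\begin{proposition}\label{profile}
There are non-decreasing functions $b,a_1,\dots,a_n$ on $[0,1]$, vanishing at $0$, with
\[
b(x)\le x,\qquad b(1)=\beta,\qquad a_i(1)\le\beta_i,
\]
and functions $c_i(x,z)$ on $\{0\le x\le z\le1\}$ with $c_i(x,x)=b(x)$, which have the following properties. Put $h_i=(1-a_i')_+$, and let $x\le x'\le z\le z'$.
\begin{enumerate}
\item[(P1)] $0\le c_i(x',z)-c_i(x,z)\le a_i(x')-a_i(x)$, and $c_i(x,z')-c_i(x,z)\le z'-z$.
\item[(P2)] $c_i(x',z)-c_i(x,z)\le c_i(x',z')-c_i(x,z')$.
\item[(P3)] For all $x_0<z_0$, the triple
\[
\big(1-\partial_xc_i(x,z_0),\ h_i(z-x),\ \partial_zc_i(x_0,z)\big)
\]
is admissible for almost all $(x,z)$ with $x_0<x<z<z_0$.
\item[(P4)] $c_i(x,z)+c_j(x,z)\le b(x)+b(z)+6\kappa$ for $i\ne j$.
\end{enumerate}
\end{proposition}

The functions $a_i$ and $c_i$ need not be continuous. By (P1), however, $c_i(\cdot,z_0)$ and $z-c_i(x_0,z)$ are non-decreasing. So the derivatives in (P3) exist almost everywhere, with $\partial_xc_i\ge0$ and $\partial_zc_i\le1$. An increment of $c_i$ in $x$ is at least the integral of $\partial_xc_i$, and an increment in $z$ is at most the integral of $\partial_zc_i$.

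\begin{proof}
Until the last step we fix $i$ and omit it.

\smallskip
{\bf Step 1: Entropy inequalities.} In this step $x,y,z,v$ are multiples of $\eta$. We suppress errors $o(\eta^3)$, since we never add more than $O(N^2)$ of them.

Write $U\preceq V$ if $U$ takes $O(1)$ values once the value of $V$ is given. Say that $U$ and $V$ are equivalent if $U\preceq V\preceq U$. Let $z\le x+y$, $y'\ge y$ and $z'\le z$. Given $\xi_{y'}$ and $t_z$, the number $p_2(\Phi'(\xi_{y'})-\Phi'(\xi_y))$ is known up to an error $O(R^{z-y})=O(R^x)$. Consequently,
\begin{gather}
\cC(x,y,z)\preceq\cC(x',y',z')\quad\text{for }x'\le x,\label{nest1}\\
\cC(x,y',z')\ \text{ is equivalent to }\ (\cC(x,y,z),\xi_{y'},t_{z'}).\label{nest2}
\end{gather}

Let $b(x)$ be the entropy of $p$ conditioned on the dyadic $R^x$-square that contains it. This function is non-decreasing, and $b(x)\le x$ by the Katz--Tao condition. By \eqref{sel1}, $b(1)=\log_R\#P$. Define
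\begin{align*}
\Gamma(x,z)&=H(T(x,z)),&D(x,y)&=\sum_{0\le v<y}H(\xi_{v+\eta}\mid T(x,x+v)),\\
g(x,z)&=H(p)-\Gamma(x,z)+D(x,z-x),&a(x)&=\log_R\mu_x+D(x,x).
\end{align*}
Then $g(x,x)=b(x)$ and $a(0)=0$. By \eqref{nest1} and \eqref{sel1}, the $v$-th term of $D$ is non-decreasing in $x$ and lies in $[\log_R\nu_v,\eta]$. Also $D(1,1)\le H(\xi_1)$, so \eqref{sel3} gives $a(1)\le\log_R\|f\|_2^2$.

Let $y=z-x$. By \eqref{nest2}, both $(T(x,z),\xi_{y+\eta})$ and $(T(x,z+\eta),t_z)$ are equivalent to $\cC(x,y+\eta,z)$. Hence
\begin{equation}\label{zstep}
g(x,z+\eta)-g(x,z)=H(t_z\mid T(x,z+\eta))\in[0,\eta].
\end{equation}
By \eqref{nest1} this quantity is non-decreasing in $x$, so $g$ satisfies (P2). For $z=x$ it is at most $H(T(x,x)\mid T(x+\eta,x+\eta))=b(x+\eta)-b(x)$. Thus $g(x,x+\eta)\le g(x+\eta,x+\eta)$, and (P2) shows that $g$ is non-decreasing in $x$.

Since $D(x+\eta,x+\eta)-D(x+\eta,x)\ge\log_R\nu_x$, we have
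\begin{equation}\label{astep}
a(x+\eta)-a(x)\ge\log_R\frac{\nu_x\mu_{x+\eta}}{\mu_x}+D(x+\eta,x)-D(x,x).
\end{equation}
Together with \eqref{sel2}, this shows that $a$ is non-decreasing and that
\begin{equation}\label{uncertainty}
D(x,y+\eta)-D(x,y)\ge\log_R\nu_y\ge\eta-\big(a(y+\eta)-a(y)\big).
\end{equation}

Let $x\ge\eta$. By \eqref{nest2}, $Q(x)$ is equivalent to $(T(x+\eta,2x),\xi_x)$. Therefore
\[
\Gamma(x,2x)-\Gamma(x+\eta,2x)=H(T(x,2x)\mid Q(x))+D(x+\eta,x)-D(x+\eta,x-\eta).
\]
Using \eqref{sel2} and \eqref{astep}, we deduce that
\begin{align*}
g(x+\eta,2x)-g(x,2x)&=H(T(x,2x)\mid Q(x))+D(x+\eta,x)-D(x,x)\\
&\le a(x+\eta)-a(x).
\end{align*}
Since $g$ satisfies (P2), it follows that
\begin{equation}\label{xstep}
0\le g(x',z)-g(x,z)\le a(x')-a(x),\qquad z/2\le x\le x'\le z .
\end{equation}

Extend all these functions to real arguments by rounding up to a multiple of $\eta$. Up to errors $o(1)$, the functions $b$ and $\Gamma$ are uniformly Lipschitz, $a$ is bounded and monotone, and $D$ is monotone in $x$ and $1$-Lipschitz in $y$. By the theorems of Arzel\`a--Ascoli and Helly, they converge everywhere along a subsequence. The convergence is uniform for $b$, for $\Gamma$, and for each $D(x,\cdot)$. From now on $a,b,g,\Gamma,D$ denote the limits. The summed forms of the inequalities above hold for them exactly.

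\smallskip
{\bf Step 2: The Furstenberg constraint.} We claim that
\begin{equation}\label{furst}
\big(1-\partial_xg(x,z),\ h(z-x),\ \partial_zg(x,z)\big)\ \text{ is admissible for a.e. }0<x<z<1.
\end{equation}
The function $\Gamma$ is Lipschitz, and $D$ is non-decreasing in each variable. So both are differentiable almost everywhere (see \cite{CC} for $D$). Fix $(x,z)$ such that, with $y=z-x$, the functions $\Gamma$, $D$ and $a$ are differentiable at $(x,z)$, $(x,y)$ and $y$ respectively. Put
\[
s=\partial_yD(x,y),\qquad u=-\partial_x\Gamma(x,z)-s,\qquad\phi=s-\partial_z\Gamma(x,z),\qquad t=u+\phi .
\]
Then $\partial_zg=\phi$ and $\partial_xg=u+\partial_xD\ge u$. By \eqref{uncertainty}, $h(y)\le s\le1$. So it is enough to prove that $u\ge s+\phi$ under the assumptions $s>0$, $\phi>0$ and $u<1$.

Take a small $w>0$, then take $R$ large in terms of $w$, and round the parameters as above. Uniformly for $0\le v\le w$ we have
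\begin{align}
H(T(x-v,z-v)\mid T(x,z))&=tv+o(w),\label{points}\\
H(T(x-w,z)\mid T(x,z))&=(u+s)w+o(w),\label{lines}\\
H(\xi_{y+v}\mid T(x-w,z-w))&\ge sv-o(w).\label{directions}
\end{align}
The first two statements follow from the differentiability of $\Gamma$. For the third, note that $(T(x-w,z-w),\xi_{y'})\preceq T(x-3w,x-3w+y')$ for $y\le y'\le y+w$. By the chain rule, the left side of \eqref{directions} is thus at least $D(x-3w,y+v)-D(x-3w,y)-o(1)$, which is $sv+o(w)$. Since $T(x-w,z)$ determines $\xi_{y+w}$, comparing \eqref{lines} with \eqref{directions} gives $u\ge0$. Hence $t>0$, and $t\le2$ by \eqref{points}.

Condition on one value of $T(x,z)$. Map its parallelogram onto $[0,1)^2$ by a translate of
\[
p\mapsto\big(R^{-x}(p_1+p_2\Phi'(\xi_y)),\ R^{-z}p_2\big).
\]
The values of $T(x-v,z-v)$ become dyadic squares of side $R^{-v}$. Put $\delta=R^{-w}$, and let $Z$ be the set of centers of the $\delta$-squares that occur. For each such square, and each value of $\xi_{y+w}$ that occurs with it, draw the line through its center with slope $R^y(\Phi'(\xi_y)-\Phi'(\xi_{y+w}))$. Since $|\Phi''|\sim1$, this slope is bounded and is a bi-Lipschitz function of $R^y\xi_{y+w}$.

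Fix $\e>0$, and take $\e'$ from Theorem \ref{RW}. If $w$ is small enough, then \eqref{points} and the uniformity of $\Omega$ show that $Z$ is a $(\delta,t,\delta^{-\e'})$-set. Likewise, by \eqref{directions}, the lines drawn through each point of $Z$ form a $(\delta,s,\delta^{-\e'})$-set. Radii between consecutive powers of $\Delta$ cost only a factor $\Delta^2=R^{o(1)}$ here. Each line is determined up to an error $O(\delta)$ by the value of $T(x-w,z)$. By \eqref{lines} and uniformity, the set of all lines has $\delta$-covering number at most $\delta^{-u-s-\e}$. Applying Theorem \ref{RW} and letting $\e\to0$, we get
\[
u\ge\min\{t,\,(s+t)/2,\,1\}.
\]
As $u<t$ and $u<1$, this means that $2u\ge s+t$, that is, $u\ge s+\phi$. This proves \eqref{furst}.

\smallskip
{\bf Step 3: Rectangles thinner than wave packets.} The bound \eqref{xstep} is available only for $z\le2x$. We therefore define
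\[
c(x,z)=\begin{cases}g(x,z),&z\le2x,\\ g(z/2,z)-a(z/2)+a(x),&z>2x.\end{cases}
\]
The function $c(\cdot,z)$ has the increments of $a$ on $[0,z/2]$ and those of $g(\cdot,z)$ on $[z/2,z]$. So \eqref{xstep} gives the first part of (P1). When $z$ is increased to $z'$, an increment of $g(\cdot,z)$ is replaced by the corresponding increment of $a$ or of $g(\cdot,z')$. Both are at least as large, which proves (P2).

If $z\le z'\le2z$, then (P2) and \eqref{zstep} give $c(x,z')-c(x,z)\le g(z,z')-g(z,z)\le z'-z$. Iterating, we obtain the second part of (P1) for $z>0$. For $z=0$ it holds because $c(0,z')\le b(z')\le z'$.

We turn to (P3). If $z<2x$, then (P2) gives $\partial_xc(x,z_0)\ge\partial_xg(x,z)$ and $\partial_zc(x_0,z)\le\partial_zg(x,z)$. So (P3) follows from \eqref{furst}. If $z>2x$, we exchange the roles of $x$ and $y=z-x$. Here $x_0<y<z<2y$, so almost everywhere
\begin{gather*}
1-\partial_xc(x,z_0)=1-a'(x)\le h(z-y),\\
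1-a'(y)\le1-(\partial_xg)(y,z),\qquad\partial_zc(x_0,z)\le(\partial_zg)(y,z).
\end{gather*}
Thus (P3) follows from \eqref{furst} at the point $(y,z)$.

\smallskip
{\bf Step 4: Transversality.} For $y<2\kappa$ we have $\xi^i_y=0$. So for $z-x<2\kappa$, the variable $T_i(x,z)$ just records an $R^x\times R^z$ parallelogram in a fixed direction that contains $p$. In the limit, $g_i(x,z)=\beta-\Gamma_i(x,z)$ for $z-x\le2\kappa$.

The fixed directions for $i$ and $j$ make an angle $R^{-\tau+o(1)}$, where $0\le\tau\le\kappa$. Hence $T_i(v,v+\tau)$ and $T_j(v,v+\tau)$ determine each other up to $R^{o(1)}$ choices, and we may put
\[
B(v)=g_i(v,v+\tau)=g_j(v,v+\tau).
\]
Since $g_i$ is non-decreasing in both variables, $b(v)\le B(v)\le b(v+\tau)$.

Let $0<w\le\kappa$. Up to $R^{o(1)}$ choices, each of $T_i(v,v+w+\tau)$ and $T_j(v,v+w+\tau)$ determines $T_i(v+w,v+w+\tau)$, and together they determine $T_i(v,v+\tau)$. By the submodularity of entropy,
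\[
g_i(v,v+w+\tau)+g_j(v,v+w+\tau)\le B(v)+B(v+w).
\]
If $v\ge x+2\kappa$, then $g$ and $c$ agree at these points, and (P2) gives
\[
\sum_{l\in\{i,j\}}\big(c_l(x,v+w+\tau)-c_l(x,v+\tau)\big)\le B(v+w)-B(v).
\]
Suppose that $z-x>3\kappa$. Add these inequalities as $v$ runs from $x+2\kappa$ to $z-\tau$. By (P1), $c_l(x,x+2\kappa+\tau)\le b(x)+3\kappa$. Therefore
\[
c_i(x,z)+c_j(x,z)\le2b(x)+6\kappa+B(z-\tau)-B(x+2\kappa)\le b(x)+b(z)+6\kappa .
\]
If $z-x\le3\kappa$, then (P4) follows directly from (P1).
\end{proof}

\subsection{Two inequalities for a single profile}
In this subsection we fix $i$ and omit it. Put
\[
\Lambda(y)=\int_0^yh,\qquad m=\max\{y\in[0,1]:\Lambda(y)=0\}.
\]
Note that $0\le h\le1$ and
\begin{equation}\label{alower}
a(y)\ge y-\Lambda(y).
\end{equation}
In particular $a(y)\ge y$ for $y\le m$. With (P1), this gives
\begin{equation}\label{start}
b(1)-a(1)\le c(m,1)-a(m)\le c(m,1)-m .
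\end{equation}

\begin{lemma}[Maximum principle]\label{maxprinciple}
Fix $x_*\in[0,1]$. For $0\le y\le1-x_*$, let
\[
M(y)=\sup\{2c(x,z)-x-z:\ x_*\le x\le z\le1,\ z-x=y\}.
\]
Then $M(y)\le M(m)-\Lambda(y)\le m-\Lambda(y)$ whenever $m\le y\le1-x_*$.
\end{lemma}

\begin{proof}
We have $M(0)\le0$, and $M(y)-y$ is non-increasing by (P1). So $M(m)\le m$, and $M$ is differentiable almost everywhere.

\smallskip
{\bf Step 1.} We show that for almost every $y$ with $h(y)>0$, we have $M(y')\le M(y)$ for all $y'>y$.

Fix $x_*\le x_0<z_0$. By (P3), for almost every $y<z_0-x_0$ with $h(y)>0$,
\[
\partial_zc(x_0,x+y)\le\partial_xc(x,z_0)\qquad\text{for a.e. }x\in(x_0,z_0-y).
\]
Here we also used $\partial_zc\le1$ and $\partial_xc\ge0$. Integration in $x$ gives
\[
c(x_0,z_0)-c(x_0,x_0+y)\le c(z_0-y,z_0)-c(x_0,z_0),
\]
and so $2c(x_0,z_0)-x_0-z_0\le M(y)$. Apply this to a maximizing sequence for each $M(y')$ with $y'$ rational. Other values of $y'$ are handled by approximation from below.

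\smallskip
{\bf Step 2.} We show that $M'(y)\le-h(y)$ for almost every $y$ with $h(y)>0$.

Let $y$ be a Lebesgue point of $h$ at which $h(y)>0$ and $M'(y)$ exists. Put $\gamma=(1+M'(y))/2$, and suppose that $2\gamma+h(y)>1$. Then $\gamma>0$. Choose $0<\gamma'<\gamma$ and $0<s'<h(y)$ with $2\gamma'+s'>1$.

For small $w>0$, choose $(x_0,z_0)$ that attains the supremum $M(y)$ up to an error $w^2$. The pairs $(x_0,z_0-w)$ and $(x_0+w,z_0)$ both compete in the supremum $M(y-w)$. It follows that
\[
\int_{z_0-w}^{z_0}\partial_zc(x_0,z)\,dz\ge\gamma w-o(w),\qquad
\int_{x_0}^{x_0+w}\big(1-\partial_xc(x,z_0)\big)\,dx\ge\gamma w-o(w).
\]
Both integrands are at most $1$, so each exceeds $\gamma'$ on a set of measure $\gtrsim w$. The product of these two sets has measure $\gtrsim w^2$. Since $y$ is a Lebesgue point, the part of the product on which $h(z-x)\le s'$ has measure $o(w^2)$. On the remaining part, the triple in (P3) is not admissible. This is a contradiction.

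\smallskip
{\bf Step 3.} The function $M^*(y)=\sup_{y'\ge y}M(y')$ is non-increasing. By Step 1 it equals $M$ almost everywhere on $\{h>0\}$, so the two derivatives agree almost everywhere on this set. By Step 2, $(M^*)'\le-h$ almost everywhere.

Let $y>m$. By the definition of $m$, there are points $y_1\in(m,y)$ arbitrarily close to $m$ with $M^*(y_1)=M(y_1)$. For these points,
\[
M(y)\le M^*(y)\le M(y_1)-\int_{y_1}^yh\le M(m)+(y_1-m)-\int_{y_1}^yh .
\]
Let $y_1\to m$.
\end{proof}

\begin{corollary}\label{window}
For all $y\in[0,1]$,
\begin{equation}\label{first}
2b(y)\le3a(y)+m .
\end{equation}
Moreover, there is an interval $[x,z]\subset[m,1]$ such that
\begin{equation}\label{firstwindow}
2b(1)-3a(1)\le2c(x,z)-b(x)-b(z)+\kappa .
\end{equation}
\end{corollary}

\begin{proof}
For $y\le m$, \eqref{first} holds because $b(y)\le y\le a(y)$. For $y\ge m$, use (P1), Lemma \ref{maxprinciple} with $x_*=0$, and \eqref{alower}:
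\[
2b(y)-2a(y)\le2c(0,y)\le y+m-\Lambda(y)\le a(y)+m .
\]

For \eqref{firstwindow}, take $x_*=m$. By \eqref{start}, $2b(1)-2a(1)\le M(1-m)+1-m$. If $m>1/2$, then $1-m\le a(1)$, so $2b(1)-3a(1)\le M(1-m)$. If $m\le1/2$, then Lemma \ref{maxprinciple} and \eqref{alower} give $M(1-m)+1-m\le M(m)+a(1)$, so $2b(1)-3a(1)\le M(m)$. In either case, choose $(x,z)$ that attains the supremum up to an error $\kappa$, and use $b(x)\le x$ and $b(z)\le z$.
\end{proof}

The next inequality does not involve $m$. This is what allows us to treat two waves with different profiles.

\begin{lemma}\label{second}
We have $\displaystyle b(1)-a(1)\le\sup_{0\le y\le1}\frac{3a(y)-y}2$.
\end{lemma}

\begin{proof}
If $m\ge1/2$, then $b(1)-a(1)\le1-m\le m\le(3a(m)-m)/2$. So assume that $m<1/2$. Let $y_0$ maximize $y/2-\Lambda(y)$ on $[m,1-m]$. Lemma \ref{maxprinciple} gives
\begin{equation}\label{part1}
c(m,m+y_0)-m\le\tfrac12\big(y_0+m-\Lambda(y_0)\big).
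\end{equation}
Put $\phi(z)=(\partial_zc(m,z))_+$. We claim that
\begin{equation}\label{part2}
\int_{m+y_0}^1\phi\le\tfrac12(y_0-m)-\Lambda(y_0).
\end{equation}
Granting this, \eqref{start}, \eqref{part1} and \eqref{alower} give
\[
b(1)-a(1)\le y_0-\tfrac32\Lambda(y_0)\le\tfrac12\big(3a(y_0)-y_0\big),
\]
as required.

To prove \eqref{part2}, apply (P3) with $(x_0,z_0)=(m,1)$. Since $\partial_xc\le a'$, the triple $(h(x),h(y),\phi(x+y))$ is admissible for almost all $x>m$, $y>0$ with $x+y<1$. By the choice of $y_0$,
\[
\int_{y_0}^{y_0+w}h\ge\frac w2\qquad\text{for }0\le w\le1-m-y_0 .
\]

Let $J$ be a large integer. For $0\le j\le J$, put $\sigma_j=j/(2J)$, and let $x_j$ be the largest minimizer of $\Lambda(x)-\sigma_jx$ on $[m,1-y_0]$. Put $x_{J+1}=1-y_0$. Then $m=x_0\le x_1\le\dots\le x_{J+1}$, and $\int_{x_j}^{x_j+w}h\ge\sigma_jw$ for $w\le x_{j+1}-x_j$. For $1\le j\le J$, Lemma \ref{mannlemma} applies to $h(x_j+\cdot)$, $h(y_0+\cdot)$ and $\phi(x_j+y_0+\cdot)$. It gives
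\[
\int_{x_j+y_0}^{x_{j+1}+y_0}\phi\le(\tfrac12-\sigma_j)(x_{j+1}-x_j).
\]
The right side vanishes for $j=J$. For $j<J$, the choice of $x_{j+1}$ gives $\Lambda(x_{j+1})-\Lambda(x_j)\le\sigma_{j+1}(x_{j+1}-x_j)$. On the interval with $j=0$ we simply use $\phi\le1$. Adding up,
\[
\int_{m+y_0}^1\phi\le(x_1-m)+\Big(\frac{x_J}2-\Lambda(x_J)\Big)-\Big(\frac{x_1}2-\Lambda(x_1)\Big)+\frac1{2J}.
\]
Since $x_J\in[m,1-m]$, we have $x_J/2-\Lambda(x_J)\le y_0/2-\Lambda(y_0)$. Also $\Lambda(x_1)\le1/(2J)$, so $x_1\to m$ as $J\to\infty$. This proves \eqref{part2}.
\end{proof}

\subsection{Main argument}

\begin{proof}[Proof of Proposition \ref{local}]
It remains to prove \eqref{goal1} and \eqref{goal2}. Let $m_i$ be the number $m$ associated with the $i$-th profile. For $I=[x,z]$, put
\[
\psi_i(I)=2c_i(x,z)-b(x)-b(z).
\]
By (P1) and (P4),
\begin{equation}\label{psi}
2\big(a_i(z)-a_i(x)\big)\ge b(z)-b(x)-\psi_i(I),\qquad\psi_i(I)+\psi_j(I)\le12\kappa\quad(i\ne j).
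\end{equation}

\smallskip
{\bf Two arcs.} Put $\omega=a_1(1)+a_2(1)-\beta+6\kappa$. We will show that
\begin{equation}\label{both}
\beta-a_i(1)\le2\omega\qquad\text{for }i=1,2 .
\end{equation}
This statement is symmetric in the two indices, so we may assume that $m_1\le m_2$. Applying \eqref{psi} to $I=[y,1]$ gives
\begin{equation}\label{defect}
a_1(y)+a_2(y)-b(y)\le\omega\qquad\text{for all }y\in[0,1].
\end{equation}
At $y=m_1$ we have $a_1(y),a_2(y)\ge y\ge b(y)$. Hence $m_1\le\omega$. Now \eqref{defect} and \eqref{first} for the first profile give
\[
3a_2(y)\le3\omega+3b(y)-3a_1(y)\le3\omega+b(y)+m_1\le y+4\omega .
\]
So Lemma \ref{second}, applied to the second profile, yields $\beta-a_2(1)\le2\omega$. Using \eqref{first} and \eqref{defect} once more,
\[
2\big(\beta-a_1(1)\big)\le a_1(1)+m_1\le\big(\omega+\beta-a_2(1)\big)+\omega\le4\omega .
\]
This proves \eqref{both}. The case $i=2$ reads $3\beta\le2a_1(1)+3a_2(1)+12\kappa$, which implies \eqref{goal1}.

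\smallskip
{\bf Many arcs.} Put $\bar a=\max_ia_i(1)$ and $F=2\beta-3\bar a$. Since $\bar a\le\max_i\beta_i$, the bound \eqref{goal2} will follow from
\begin{equation}\label{last}
2\bar a\ge\beta+(n-1)F-O(n^2\kappa).
\end{equation}
This is clear if $F\le0$, so let $F>0$. By \eqref{first}, $m_i\ge F$ for every $i$. Thus $a_i(F)\ge F\ge b(F)$. By \eqref{firstwindow}, there are intervals $I_i\subset[F,1]$ with $\psi_i(I_i)\ge F-\kappa$. Their endpoints divide $[F,1]$ into a family $\mathcal I$ of at most $2n+1$ intervals.

By (P2), $\psi_i([x,z])\le\psi_i([x,v])+\psi_i([v,z])$ for $x\le v\le z$. Writing $\tilde\psi_i=\psi_i-6\kappa$, we obtain
\[
\sum_{I\in\mathcal I}\tilde\psi_i(I)_+\ge F-O(n\kappa)\qquad\text{for every }i .
\]
By \eqref{psi}, $\tilde\psi_i(I)+\tilde\psi_j(I)\le0$ for $i\ne j$. So if one of the numbers $\tilde\psi_i(I)$ is positive, each of the other $n-1$ is at most its negative. In all cases,
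\[
-\sum_i\tilde\psi_i(I)\ge(n-2)\sum_i\tilde\psi_i(I)_+ .
\]
Sum the first inequality in \eqref{psi} over $i$ and over $I\in\mathcal I$. With the last two displays, this gives
\[
2n(\bar a-F)\ge n(\beta-F)-\sum_{I\in\mathcal I}\sum_i\psi_i(I)\ge n(\beta-F)+n(n-2)F-O(n^3\kappa).
\]
Dividing by $n$, we obtain \eqref{last}.
\end{proof}

\section{Applications}

\subsection{The broad operator}

\begin{proof}[Proof of Corollary \ref{broad}]
Since the curvature does not vanish, each $\sigma\in\Sigma$ is $K^{-1}$-transverse to all but $O(1)$ arcs of $\Sigma$. Let $n=\lceil1/\e\rceil$. If $A\ge C/\e$ with $C$ large, any $A$ arcs of $\Sigma$ include $n$ that are pairwise $K^{-1}$-transverse. Hence
\[
\Br_AE_Sf\le\max_{\sigma_1,\dots,\sigma_n}\ \min_i|E_S(f{\bf 1}_{\sigma_i})|,
\]
where the maximum runs over $O_n(K^n)$ pairwise $K^{-1}$-transverse tuples. Apply Theorem \ref{multi} to each tuple with $\e/2$ in place of $\e$. Since $\alpha_n-\frac16=\frac1{6(3n-1)}\le\e/2$, the first assertion follows.

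In the setting of \eqref{wu} we have $|X|\lesssim R$, and $A\ge R^{\e'}\ge2C/\e$ once $R$ is large. Bounded $R$ is trivial. Apply the first assertion with $\e/2$, and note that $K^{2C/\e}\le R^{2C\e^3}\le R^{\e/2}$ for small $\e$.
\end{proof}

\subsection{The bilinear maximal Schr\"odinger operator}

\begin{proof}[Proof of Corollary \ref{schrodinger}]
The two solutions are extensions from transverse arcs of a parabola. In each strip $[k,k+1]\times\R$, $k\in\Z$, choose a point where the modulus of their product is at least half of its supremum on the strip. Every finite subset of these points is a Katz--Tao $1$-set with an absolute constant. Apply \eqref{discrete} with $q_1=q_2=r$.
\end{proof}

\end{document}
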